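\documentclass[a4paper,12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\def\T{\mathrm{T}}
\def\di{{\rm d}}
\def\vol{{\mathrm{vol}}}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\F{\mathcal{F}}
\def\Im{\mathrm{Im}\,}
\let\p\partial

\begin{document}

\title{Almost Kähler structures on compact Kähler surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An almost Kähler structure on a Riemannian manifold is an orthogonal almost complex structure with closed fundamental form. We prove that on a compact Kähler surface every such structure is parallel. No assumption on the curvature is needed. As a consequence, a Kähler metric on a compact complex surface is geometrically formal if and only if all its harmonic forms are parallel.
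\end{abstract}
\maketitle

\section{Introduction}

An orthogonal almost complex structure $I$ on a Riemannian manifold $(M,g)$ is called {\em almost Kähler} if the 2-form $g(I\cdot,\cdot)$ is closed, and {\em Kähler} if it is parallel. The Kähler structures of a given metric are determined by its holonomy group, but no such criterion is known for almost Kähler structures (see the survey \cite{ad}). In dimension 4 they correspond to the self-dual or anti-self-dual harmonic 2-forms of constant length $\sqrt2$.

Integrability results usually require a condition on the curvature. The best known problem of this kind is Goldberg's conjecture \cite{go} that almost Kähler structures on compact Einstein manifolds are Kähler. Sekigawa \cite{sek} proved it for non-negative scalar curvature.

A basic case is that of a metric which is itself Kähler. Apostolov, Drăghici and Moroianu \cite{adm} studied Kähler manifolds with a second, commuting, almost Kähler structure, in particular those whose Ricci tensor has two constant eigenvalues. On a Kähler surface, such a second structure induces the opposite orientation. They showed that a compact Kähler surface with two distinct constant Ricci eigenvalues is locally a product, except possibly on surfaces of general type with positive signature. For structures inducing the complex orientation see \cite{dsn}, and for related recent work see \cite{dp}.

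The same structures appear, with no curvature condition at all, in the study of {\em geometrically formal} metrics, those for which products of harmonic forms are harmonic \cite{kot}, \cite{na}. Indeed, the harmonic forms of such a metric have constant length. For surfaces with $b_1=0$ and $b^+=b^-=1$, formality of a Kähler metric amounts to the existence of an almost Kähler structure of opposite orientation (cf. \cite{sf}).

In this paper we determine the almost Kähler structures of all compact Kähler surfaces. The case of the complex orientation is elementary (Proposition \ref{positive}). Our main result (Theorem \ref{main}) states that {\em every almost Kähler structure compatible with a smooth Kähler metric on a compact complex surface is Kähler}. If it induces the opposite orientation, the metric is thus locally a product of Riemann surfaces. In Corollary \ref{formal} we deduce a description of the geometrically formal Kähler surfaces. The theorem fails for complete surfaces and for compact threefolds (Example \ref{kuga}).

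Our first step resembles the method used by Moroianu and Pilca \cite{mp} for conformal product structures. One encodes a splitting $\T M=T_1\oplus T_2$ by a symmetric involution $S$, computes the action of the curvature on $S$ from a first order equation, and then applies the Kähler symmetries and Stokes' Theorem. In \cite{mp} the resulting integral identity has a sign, which forces rigidity. Here it only shows that the normal bundle of each of the two foliations is negative along the leaves, unless the foliation is holomorphic.

We therefore apply this negativity to derivatives of $S$ of arbitrarily high order. These define a formal curve in each cotangent space of $M$. We show in turn that the curves are convergent, algebraic, and parametrized by polynomials (Theorem \ref{poly}). The leading coefficient of the parametrization is a twisted holomorphic 1-form. Its existence contradicts a degree inequality along the other foliation, except in one situation which is excluded by the Enriques--Kodaira classification.

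Several ingredients are borrowed. The involution $S$ already appears in \cite{adm}. The curvature formula for the normal bundle of a Monge--Ampère foliation goes back to Bedford and Burns \cite{bb} (see also \cite{kp}, \cite{th}). Viewing the graph of the differential of a potential inside a twisted cotangent bundle is an idea of Semmes \cite{sem} and Donaldson \cite{do}. The principle that positivity forces algebraicity and rationality is due to Bogomolov and McQuillan \cite{bm} and Bost \cite{bo} (see also \cite{cp}). The plurisubharmonic variation of the Bergman kernel is classical \cite{gr}, \cite{my}.

\section{Preliminaries}

\subsection{Classes and currents}
Throughout, $(M,g,J)$ is a compact connected Kähler manifold of complex dimension 2, with Kähler form $\omega$, canonical bundle $K$, Levi-Civita connection $\nabla$ and curvature $R$. A dot denotes the intersection product, in which a line bundle stands for its first Chern class. We use two standard facts.

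{\em Hodge index theorem.} If $x,y\in H^{1,1}(M,\R)$ satisfy $x\neq0$, $x^2=x\cdot y=0$ and $y^2\ge0$, then $y\in\R x$.

{\em Siu decomposition} (\cite{siu}, \cite[\S 6]{de}). Every closed positive $(1,1)$-current on $M$ is the sum of a convergent series $\sum\lambda_j[C_j]$, with $\lambda_j>0$ and $C_j$ irreducible curves, and of a closed positive current whose class is nef.

Recall that nef classes have non-negative square, and that an irreducible curve with $C^2\ge0$ is nef.

\subsection{The involution}\label{inv}
Let $I$ be an almost Kähler structure on $(M,g)$ inducing the orientation opposite to that of $J$, with fundamental form $\Omega$. Then $I$ and $J$ commute, and $S:=-IJ$ is a symmetric involution. Its eigenbundles $T_1$ and $T_2$, for the eigenvalues $1$ and $-1$, are $J$-invariant of real rank 2. Their area forms
$$\omega_1=\tfrac12(\omega+\Omega),\qquad \omega_2=\tfrac12(\omega-\Omega)$$
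are closed semi-positive $(1,1)$-forms, with $\omega_1^2=\omega_2^2=0$ and $\omega_1\wedge\omega_2=\vol$. Hence $T_1=\ker\omega_2$ and $T_2=\ker\omega_1$ are tangent to smooth foliations $\F_1$ and $\F_2$ by complex curves. Replacing $I$ by $-I$ exchanges the indices.

Let $L_j:=T_j^{1,0}$, let $\xi_j$ be a local unit section of $L_j$, and let $\eta^1,\eta^2$ be the dual coframe, so that $\omega_j=i\eta^j\wedge\bar\eta^j$. Write
$$\nabla\xi_1=A_1\otimes\xi_1-\bar\tau\otimes\xi_2,\qquad \nabla\xi_2=\tau\otimes\xi_1+A_2\otimes\xi_2,$$
with $A_1,A_2$ imaginary. Then $(\nabla S)\xi_2=-2\tau\otimes\xi_1$, and
\begin{equation}\label{struct}
\di\eta^1=-A_1\wedge\eta^1-\tau\wedge\eta^2,\qquad \di\eta^2=\bar\tau\wedge\eta^1-A_2\wedge\eta^2.
\end{equation}

\begin{lemma}\label{first}
There are local complex functions $a,b$ such that $\tau=-a\bar\eta^1+\bar b\eta^2$. The subbundle $L_2$ is holomorphic if and only if $a\equiv0$, the subbundle $L_1$ is holomorphic if and only if $b\equiv 0$, and $I$ is parallel if and only if $a\equiv b\equiv0$.
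\end{lemma}
\begin{proof}
By \eqref{struct}, the $(2,1)$-part of $\di(\eta^1\wedge\bar\eta^1)=0$ is
$$-\tau(\xi_1)\,\eta^1\wedge\eta^2\wedge\bar\eta^1+\overline{\tau(\bar\xi_2)}\,\eta^1\wedge\eta^2\wedge\bar\eta^2.$$
Thus $\tau(\xi_1)=\tau(\bar\xi_2)=0$. The three other properties mean respectively that $\tau^{0,1}=0$, that $(\bar\tau)^{0,1}=0$, and that $\tau=0$.
\end{proof}

The functions $|a|$ and $|b|$ are globally defined, and we put
$$\alpha:=\frac1{2\pi}\int_M|a|^2\vol,\qquad \beta:=\frac1{2\pi}\int_M|b|^2\vol.$$

\subsection{The curvature identity}
\begin{lemma}\label{curv}
The connection induced by $\nabla$ on $L_1$ has curvature $\di A_1$, with $\di A_1(\xi_2,\bar\xi_2)=-|a|^2$. Consequently
\begin{equation}\label{deg}
L_1\cdot\omega_1=-\alpha,\qquad L_2\cdot\omega_2=-\beta.
\end{equation}
\end{lemma}
\begin{proof}
Differentiating the formula for $\nabla S$ gives
$$(R_{X,Y}S)\xi_2=-2\big(\di\tau+(A_1-A_2)\wedge\tau\big)(X,Y)\,\xi_1.$$
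Take $X=\xi_1$ and $Y=\bar\xi_2$. The multiples of $\bar\eta^1$ and of $\eta^2$ do not contribute, so by \eqref{struct} the $\xi_1$-component of $R_{\xi_1,\bar\xi_2}\xi_2$ equals
$$(-a\,\di\bar\eta^1+\bar b\,\di\eta^2)(\xi_1,\bar\xi_2)=-|a|^2-|b|^2.$$
Since $g$ is Kähler, $R_{\xi_1,\xi_2}=0$, and the Bianchi identity yields $R_{\xi_1,\bar\xi_2}\xi_2=R_{\xi_2,\bar\xi_2}\xi_1$. The $\xi_1$-component of the latter vector is
$$(\di A_1-\tau\wedge\bar\tau)(\xi_2,\bar\xi_2)=\di A_1(\xi_2,\bar\xi_2)-|b|^2.$$
This proves the first claim. Integrating $\frac i{2\pi}\di A_1\wedge\omega_1$ gives the first equality in \eqref{deg}, and the second follows by symmetry.
\end{proof}

\section{Almost Kähler structures inducing the complex orientation}

The following fact is well known.

\begin{prop}\label{positive}
Every closed self-dual $2$-form of constant length on $(M,g,J)$ is parallel.
\end{prop}
\begin{proof}
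Such a form is harmonic, hence so are its components of pure type. It thus equals $t\omega+\sigma+\bar\sigma$, where $t$ is constant and $\sigma$ is a holomorphic section of $K$, necessarily of constant length. A holomorphic section of constant length of a Hermitian line bundle is parallel for the Chern connection.
\end{proof}

\section{Positivity along the leaves}

From now on we work in the setting of \S\ref{inv}. In this section and the next, {\em leaf} means leaf of $\F_2$, and a {\em saturated} set is a union of leaves. All statements have counterparts for $\F_1$.

The restriction of a 2-form $\psi$ to the leaves determines $\psi\wedge\omega_1$. Hence the operator $\Box$ defined by $i\p\bar\p f\wedge\omega_1=(\Box f)\vol$ is a constant multiple of the Laplacian of the leaves. By Stokes' Theorem, $\int_M\Box f\,\vol=0$, also when $f$ is a distribution.

A smooth line bundle $E$ is {\em leafwise holomorphic} if it is given by smooth local frames whose transition functions are holomorphic on the leaves. For a Hermitian metric on $E$ and such frames $e$, the function $k_E:=-\Box\log|e|^2$ is globally defined. The Chern connections along the leaves extend to a unitary connection on $M$, whose Chern form $c_E$ satisfies $2\pi c_E\wedge\omega_1=k_E\vol$.

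The normal bundle $N:=\T^{1,0}M/L_2\cong L_1$ is leafwise holomorphic. Its Chern connection along the leaves is induced by $\nabla$, so $k_N=-|a|^2$ by Lemma \ref{curv}.

For a finite positive measure $\mu$ on $M$, we denote by $\mu\omega_1$ the positive $(1,1)$-current $\psi\mapsto\int_M\frac{\psi\wedge\omega_1}{\vol}\,\di\mu$.

\begin{lemma}\label{hodge}
Assume that $\mu\neq0$, that $\mu\omega_1$ is closed, and that every compact leaf of positive $\mu$-measure has self-intersection zero. Then $[\mu\omega_1]=t[\omega_1]$ for some $t>0$.
\end{lemma}
\begin{proof}
We have $[\mu\omega_1]\cdot\omega_1=0$. Each curve $C_j$ in the Siu decomposition of $\mu\omega_1$ therefore satisfies $C_j\cdot\omega_1=0$. It is thus tangent to $T_2$, so it is a compact leaf, and it has positive measure. By assumption $C_j^2=0$. Hence $[\mu\omega_1]$ is nef, and the Hodge index theorem applies. Intersecting with $\omega_2$ shows that $t>0$.
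\end{proof}

\begin{lemma}\label{stokes}
Let $E$ be a leafwise holomorphic Hermitian line bundle. Then $E\cdot\omega_1\ge0$ in each of the following cases:
\begin{enumerate}
\item[(i)] $E$ has a smooth leafwise holomorphic section which is not identically zero.
\item[(ii)] There is a bounded measurable function $f$ on $M$, positive almost everywhere, which locally coincides almost everywhere with $\Psi(\sigma)|e|^2$. Here $e$ is a leafwise holomorphic frame of $E$, $\sigma$ is a smooth leafwise holomorphic map to a domain of some $\C^k$, and $\log\Psi$ is plurisubharmonic on this domain.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (i), let $f$ be the square norm of the section. It has the local form described in (ii), with $\Psi=|\cdot|^2$. In both cases, for every $\varepsilon>0$,
$$\Box\log(f+\varepsilon)\ge-\frac f{f+\varepsilon}\,k_E$$
in the sense of distributions. Indeed, if $\log\Psi$ is smooth, this follows from $\Box\log f\ge-k_E$ and the convexity of $x\mapsto\log(e^x+\varepsilon)$. In general, one approximates $\log\Psi$ locally by a decreasing sequence of smooth plurisubharmonic functions. Integrating over $M$ and letting $\varepsilon\to0$ gives
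$$\int_{\{f>0\}}k_E\vol\ge0.$$
This settles (ii). In case (i), let $O$ be the open saturated set formed by the leaves which meet $\{f>0\}$. The zeros of $f$ on these leaves are isolated, so $O\setminus\{f>0\}$ has measure zero. The current $1_O\,\omega_1$ is closed, and by Lemma \ref{hodge} its class is $t[\omega_1]$ with $t>0$. The last integral thus equals $2\pi t\,E\cdot\omega_1$.
\end{proof}

We next turn the negativity of $N$ on average into pointwise negativity.

\begin{prop}\label{uniform}
If $\alpha>0$, there exists $v\in C^\infty(M)$ such that $|a|^2+\Box v>0$ everywhere.
\end{prop}
\begin{proof}
Suppose not. By the Hahn--Banach Theorem, there is a probability measure which annihilates $\Box\, C^\infty(M)$ and for which the integral of $|a|^2$ vanishes. A measure annihilating the image of the leafwise Laplacian is called harmonic, and its support is saturated \cite{ga}. We thus obtain a non-empty closed saturated set $F$ on which $a=0$.

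Let $\delta$ be the distance to $F$, and $Y$ a smooth vector field tangent to $T_2$. We claim that
\begin{equation}\label{dist}
|\di\delta(Y)|\le C\delta^2\quad\text{almost everywhere},
\end{equation}
with $C$ depending only on $Y$. On $F$ we have $\di\delta=0$ almost everywhere. Let $x\notin F$ be a point where $\delta$ is differentiable, and let $c$ be a shortest unit speed geodesic from $F$ to $x$. Then $\di\delta_x(Y)=h(\delta(x))$, where $h:=g(\dot c,Y)$. Since $F$ is saturated, $\dot c(0)\in T_1$, so $h(0)=0$. Since $\tau$ vanishes on $T_1$ at $c(0)$, we also have $h'(0)=g(\dot c(0),\nabla_{\dot c(0)}Y)=0$. As $h''$ is uniformly bounded, \eqref{dist} follows.

Let $f_\varepsilon$ be the multiple of $(\delta+\varepsilon)^{-5}$ with integral 1. The integral of $(\delta+\varepsilon)^{-5}$ tends to infinity as $\varepsilon\to0$. Hence a subsequence of $f_\varepsilon\vol$ converges to a probability measure $\mu$ supported in $F$. The form $\di(f_\varepsilon\omega_1)=\di f_\varepsilon\wedge\omega_1$ only involves derivatives along $T_2$. By \eqref{dist}, its mass is at most a constant times $\int_M\delta f_\varepsilon\vol$, which tends to 0. So $\mu\omega_1$ is closed.

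A compact leaf contained in $F$ has flat normal bundle by Lemma \ref{curv}, hence self-intersection zero. Lemma \ref{hodge} now gives $t>0$ such that
$$-t\alpha=L_1\cdot[\mu\omega_1]=-\frac1{2\pi}\int_M|a|^2\di\mu=0,$$
which is a contradiction.
\end{proof}

\section{The curves associated to a non-holomorphic foliation}

This section is devoted to the following result.

\begin{thm}\label{poly}
Assume that $\alpha>0$. Then:
\begin{enumerate}
\item[(i)] $K\cdot\omega_1\ge3\alpha$.
\item[(ii)] There exist a holomorphic line bundle $\mathcal L$, smoothly isomorphic to $L_1$, an integer $d\ge2$, and a non-zero holomorphic section $\Theta$ of $\Omega^1_M\otimes\mathcal L^{d}$.
\end{enumerate}
\end{thm}

\subsection{Formal curves}
By a {\em chart} we mean a ball $U\subset M$ with holomorphic coordinates $z=(z_1,z_2)$ and a smooth real function $\phi$ such that $\omega_1=i\p\bar\p\phi$ and $\phi_{z_1\bar z_1}>0$. Put $p:=\phi_{z_1}$.

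The $(0,1)$-form $\bar\p p$ is nowhere zero and has kernel $\bar L_2$. A smooth function $f$ is thus leafwise holomorphic if and only if $\bar\p f=(\mathcal Df)\,\bar\p p$ for some function $\mathcal Df$. Applying $\bar\p$ to this relation shows that $\mathcal Df$ is again leafwise holomorphic. As $\phi_{z_2}$ is leafwise holomorphic, we can define $H_j:=\frac1{j!}\mathcal D^j(\phi_{z_2})$ for $j\ge0$. These functions satisfy
\begin{equation}\label{rec}
\bar\p H_j=(j+1)H_{j+1}\,\bar\p p.
\end{equation}
The form $\nu:=\di z_1+H_1\di z_2$ is a leafwise holomorphic frame of the annihilator $N^*$ of $L_2$. By Lemma \ref{first} and \eqref{rec}, $a$ vanishes identically on $U$ if and only if $H_2$ does.

For $x\in U$, consider the formal curve through the origin of $\Omega^1_{M,x}\cong\C^2$ given by
$$C_x:\quad t\longmapsto t\,\di z_1+\sum_{j\ge1}H_j(x)t^j\,\di z_2.$$
Its tangent line is $N^*_x$. By \eqref{rec}, $C_x$ is the image of the purely anti-holomorphic part of the Taylor series of $\p\phi$ at $x$, with the constant term removed. This description is invariant under holomorphic changes of coordinates, and under adding a holomorphic form to $\p\phi$. Hence $C_x$ does not depend on the chart.

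\subsection{Convergence}
\begin{lemma}\label{conv}
Every point of $M$ lies in a chart $U$ for which there are a disc $D\subset\C$, containing $p(U)$ as a relatively compact subset, and a holomorphic function $H$ on $U\times D$, such that $H(z,q)=\sum_{j\ge0}H_j(z)(q-p(z))^j$.
\end{lemma}
\begin{proof}
Multiply the metric of $N^*$ by $e^{-v}$, where $v$ is given by Proposition \ref{uniform}, and keep the metric of its orthogonal complement in $\Omega^1_M$. Then $\Box\log|e|^2$ is negative and bounded away from zero, for all leafwise holomorphic frames $e$ of $N^*$.

In a unitary basis $(e_0,f_0)$ of $\Omega^1_{M,x}$ with $e_0\in N^*$, the curve $C_x$ reads $te_0+h(t)f_0$, where $h(t)=\sum_{j\ge2}h_jt^j$. The moduli $|h_j|$ are continuous functions on $M$. Let $m_j$ be their maxima. We will prove that $m(t):=\sum_{j\ge2}m_jt^j$ has positive radius of convergence.

There are constants $\theta\in(0,1)$ and $c\ge1$ with the following property. Every $x\in M$ is the center of a closed holomorphic disc $B$ in its leaf, carrying a holomorphic frame $(e,f)$ of $\Omega^1_M$, continuous up to the boundary, such that:
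\begin{itemize}
\item $e$ spans $N^*$, $|e|=1$ on $\p B$, and $|e(x)|\ge\theta^{-1}$;
\item $f(x)$ is a unit vector orthogonal to $e(x)$;
\item on $\p B$ we have $f=\lambda(f_0+\lambda'e)$, where $(e,f_0)$ is unitary, $|\lambda|^{-1}\le c$ and $|\lambda'|\le c$.
\end{itemize}
To see this, cover $M$ by finitely many charts, and take for $B$ the graph over a disc of fixed small radius in the coordinate $z_2$. Let $e$ be the product of $\nu$ with the exponential of a holomorphic function on $B$, chosen so that $|e|=1$ on $\p B$. The function $\log|e|^2$ vanishes on $\p B$, and its Laplacian lies between two negative constants independent of $x$. So $|e(x)|$ lies between two constants greater than 1. Finally, take for $f$ the appropriate linear combination of $\di z_2$ and $e$ with constant coefficients.

For $y\in B$, write $C_y$ as $se+k(s)f$. The coefficients $k_j$ of $k$ are holomorphic functions of $y$. On $\p B$, the series $\tilde k:=\lambda k$ satisfies $\tilde k(s)=h(s+\lambda'\tilde k(s))$. It is therefore dominated coefficientwise by the unique formal solution $\kappa(s)=\sum_{j\ge2}\kappa_js^j$ of
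\begin{equation}\label{maj}
\kappa(s)=m(s+c\kappa(s)).
\end{equation}
By the maximum principle, $|k_j(x)|\le c\kappa_j$. Since $|h_j(x)|=|k_j(x)|\,|e(x)|^{-j}$, we obtain
\begin{equation}\label{mj}
m_j\le c\,\theta^j\kappa_j,\qquad\forall j\ge2.
\end{equation}

Fix $\rho\in(\theta,1)$ and $j_0\ge2$ such that $c\theta^j\le\frac12\rho^j$ for $j>j_0$. Let $m^{(n)}$ be the truncation of $m$ at degree $n$, and let $\kappa^{(n)}$ solve \eqref{maj} with $m^{(n)}$ in place of $m$. The series $\kappa^{(n)}$ and $\kappa$ agree up to degree $n$. So \eqref{mj} gives, for $n\ge j_0$ and $r>0$,
$$m^{(n)}(r)\le m^{(j_0)}(r)+\tfrac12\kappa^{(n)}(\rho r).$$
Assume that
\begin{equation}\label{boot}
c\,m^{(n)}(r)\le(1-\rho)r.
\end{equation}
The series $\kappa^{(n)}$ is the coefficientwise increasing limit of the iterates of the map $k\mapsto m^{(n)}(s+ck)$, starting from 0. By induction and \eqref{boot}, the values of all these iterates at $s=\rho r$ are at most $m^{(n)}(r)$. Hence $\kappa^{(n)}(\rho r)\le m^{(n)}(r)$, and so $m^{(n)}(r)\le2m^{(j_0)}(r)$.

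Choose $r_0>0$ such that $2c\,m^{(j_0)}(r)<(1-\rho)r$ on $(0,r_0]$. For each $n\ge j_0$, the inequality \eqref{boot} is strict for small $r$, and by what we just proved it cannot become an equality on $(0,r_0]$. Therefore $m^{(n)}(r_0)\le2m^{(j_0)}(r_0)$ for all $n\ge j_0$, and $m$ converges at $r_0$.

The curves $C_x$ are thus graphs of uniformly bounded holomorphic functions on a disc of fixed radius. By the inverse function theorem, in each chart we have $|H_j|\le C^{j+1}$ locally uniformly, for some $C$. After shrinking $U$, the series defining $H$ converges uniformly on $U\times D$ for a suitable disc $D$. By \eqref{rec}, $\bar\p$ of its $n$-th partial sum equals $(n+1)H_{n+1}(q-p)^n\bar\p p$. This also tends uniformly to 0 if $U$ and $D$ are small enough. Hence $H$ is holomorphic.
\end{proof}

From now on all charts are as in Lemma \ref{conv}. The map $q\mapsto q\,\di z_1+H(x,q)\,\di z_2$ parametrizes the translate $\p\phi(x)+C_x$. For two overlapping charts we thus have, near $q=p(z)$,
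\begin{equation}\label{trans}
q'\di z_1'+H'(z',q')\,\di z_2'=q\,\di z_1+H(z,q)\,\di z_2+\psi,
\end{equation}
where $\psi:=\p\phi'-\p\phi$ is a holomorphic 1-form and $q'=q'(z,q)$ is holomorphic. Moreover, $\nu=\frac{\p q'}{\p q}\nu'$ at $q=p(z)$.

If $\Phi$ is holomorphic on $U\times D$, then $\Phi(z,p(z))$ is leafwise holomorphic, and $\mathcal D$ maps it to $\Phi_q(z,p(z))$. In particular, $\Phi(z,p(z))\equiv0$ implies $\Phi\equiv0$.

\subsection{Algebraicity}
Fix $n\ge1$ and put $r:=\frac{(n+1)(n+2)}2$. Let $W_n(z,q)$ be the Wronskian, with respect to $q$, of the $r$ functions $q^iH(z,q)^j$ with $i+j\le n$.

An affine transformation of $\C^2$ whose linear part has determinant $\lambda$ acts on the polynomials of degree at most $n$ with determinant $\lambda^{nr/3}$. A change of variable multiplies the Wronskian of $r$ functions by the $\binom r2$-th power of its derivative. By \eqref{trans}, the expressions
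$$W_n(z,p(z))\,(\di z_1\wedge\di z_2)^{nr/3}\otimes\nu^{-\binom r2}$$
therefore define a global smooth leafwise holomorphic section of $K^{nr/3}\otimes N^{\binom r2}$. If this section is not identically zero, then Lemma \ref{stokes}(i) and \eqref{deg} give $\frac{nr}3K\cdot\omega_1\ge\binom r2\alpha$, that is,
\begin{equation}\label{wr}
K\cdot\omega_1\ge\tfrac34(n+3)\,\alpha.
\end{equation}
For $n=1$ we have $W_1(z,p(z))=\pm2H_2$, which is non-zero somewhere because $\alpha>0$. This proves Theorem \ref{poly}(i).

For large $n$ the inequality \eqref{wr} fails, so $W_n\equiv0$ on $U\times D$ in every chart. For each $z$, the functions $q^iH(z,q)^j$ are then linearly dependent over $\C$. Hence all $r\times r$ minors of the matrix of their Taylor coefficients in $q$ vanish in the integral domain $\mathcal O(U)$. It follows that $P(z,q,H(z,q))\equiv0$ for some non-zero polynomial $P\in\mathcal O(U)[q,y]$.

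We now put the Riemann surfaces of the algebraic functions $H(z,\cdot)$ into a family. Choose $P$ of minimal degree in $y$. The product of its leading coefficient and of its discriminant with respect to $y$ is a non-zero element of $\mathcal O(U)[q]$. For $z$ outside a proper analytic subset $Z\subset U$, the distinct roots $q_i(z)$ of this product are constant in number and locally holomorphic.

Let $V\subset U\setminus Z$ be a small ball. The equation $P=0$ defines a finite unramified covering of the complement in $V\times\C$ of the graphs of the $q_i$. This complement is a trivial smooth fibre bundle over $V$. Take the connected component of the covering which contains the graph of $H$, and complete it using suitable roots of $q-q_i(z)$ and of $q^{-1}$ as coordinates. We obtain a holomorphic family $(X_z)_{z\in V}$ of compact connected Riemann surfaces, in which the added points form disjoint holomorphic sections. The functions $q$ and $y$ are meromorphic on the total space, and holomorphic outside these sections. The graph of $H$ gives embeddings $\iota_z:D\to X_z$, holomorphic in $z$.

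Let $\Pi_z\subset X_z$ be the set of points on those sections which belong to the polar divisor of $q$ or of $y$. It is non-empty and disjoint from $\iota_z(D)$. For almost every $z$, the curve $X_z\setminus\Pi_z$ is the normalization of the irreducible affine curve containing $C_z$, up to translation. The point $o_z:=\iota_z(p(z))$ corresponds to the branch $C_z$, and the tangent space at $o_z$ is identified with $N^*_z$ by $\frac\p{\p q}\mapsto\nu$.

Thus, for almost every $z$, the triple $(X_z,\Pi_z,o_z)$ and this identification are independent of the chart. The genus $\gamma$ of $X_z$ and the cardinality of $\Pi_z$ are constant on the connected set $U\setminus Z$, so they are the same in all charts.

\subsection{Polynomial parametrization}
\begin{lemma}\label{affine}
The genus $\gamma$ is zero, and $\Pi_z$ consists of one point.
\end{lemma}
\begin{proof}
Suppose otherwise. We define a compact set $\mathcal S_z$ of 1-forms on $X_z$ as follows. If $\gamma\ge1$, it is the set of holomorphic forms $\sigma$ with $i\int\sigma\wedge\bar\sigma=1$. If $\gamma=0$ and $\Pi_z$ has at least two points, it is the finite set of forms having exactly two poles, both simple and in $\Pi_z$, with residues $1$ and $-1$. Put
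$$\Psi(z,q):=\max_{\sigma\in\mathcal S_z}\left|\frac{\iota_z^*\sigma}{\di q}(q)\right|^2,\qquad (z,q)\in(U\setminus Z)\times D.$$
This function is continuous. It is positive, since in both cases the forms in $\mathcal S_z$ have no common zero. We claim that $\log\Psi$ is plurisubharmonic, and that $\Psi\le16\varrho^{-2}$, where $\varrho$ is the distance from $q$ to $\p D$.

Let first $\gamma\ge1$. Locally in $z$, choose a symplectic basis of the first homology of $X_z$. The normalized holomorphic differentials $\sigma_1,\dots,\sigma_\gamma$ and the period matrix $\Lambda(z)$ depend holomorphically on $z$. Writing $\iota_z^*\sigma_j=s_j(z,q)\di q$, the Riemann bilinear relations give
$$\log\Psi=\max_{0\ne w\in\C^\gamma}\Big(\log\Big|\sum_jw_js_j\Big|^2-\log\big(2\,\Im(\bar w^t\Lambda w)\big)\Big).$$
Each $\Im(\bar w^t\Lambda w)$ is positive and pluriharmonic, so $\log\Psi$ is plurisubharmonic. As $\iota_z$ is injective, the mean value inequality gives $\Psi\le(2\pi\varrho^2)^{-1}$.

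Let now $\gamma=0$. Locally in $z$, the function $\log\Psi$ is the maximum of finitely many pluriharmonic functions. Each form in $\mathcal S_z$ equals $\di\chi/\chi$ for an isomorphism $\chi:X_z\to\C\mathrm P^1$. The function $\chi\circ\iota_z$ is univalent on $D$ and omits $0$ and $\infty$. By Koebe's one-quarter theorem, its logarithmic derivative has modulus at most $4/\varrho$. This proves the claim.

Being locally bounded from above, $\log\Psi$ extends to a plurisubharmonic function on $U\times D$. The function $f:=\Psi(z,p(z))\,|\nu^{-1}|^2$ is the maximal square norm of $\sigma(o_z)\in N_z$ for $\sigma\in\mathcal S_z$. It is therefore well defined almost everywhere on $M$, bounded, and positive almost everywhere. Lemma \ref{stokes}(ii) gives $N\cdot\omega_1\ge0$, which contradicts \eqref{deg}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{poly}(ii)]
Let $q_0$ be the center of $D$. By Lemma \ref{affine}, for $z\in U\setminus Z$ there is a unique isomorphism $X_z\setminus\Pi_z\to\C$ whose composition $u(z,\cdot)$ with $\iota_z$ satisfies $u(z,q_0)=0$ and $u_q(z,q_0)=1$. The function $u$ is holomorphic on $(U\setminus Z)\times D$ and univalent in $q$. By Koebe's growth theorem it is locally bounded near $Z\times D$, so it extends holomorphically to $U\times D$. By Hurwitz's theorem, $u_q$ vanishes nowhere.

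For $z\notin Z$, the functions $q$ and $y$ are polynomials in $u$, of degree bounded independently of $z$. Their coefficients are, up to factorials, the iterated derivatives with respect to $u_q^{-1}\frac\p{\p q}$ at $q=q_0$, so they are holomorphic on all of $U$. Hence
\begin{equation}\label{param}
q\,\di z_1+H(z,q)\,\di z_2=\sum_{j=0}^{d}c_j\,u(z,q)^j,
\end{equation}
where the $c_j$ are holomorphic 1-forms on $U$ and $c_d\not\equiv0$.

Consider a second chart. For almost every $z$ in the overlap, $u$ and $u'$ are two isomorphisms from the same curve to $\C$. The nowhere vanishing holomorphic function $\lambda:=\p u'/\p u$ is thus independent of $q$, and $u'-\lambda u$ also depends only on $z$. Comparing \eqref{trans} and \eqref{param}, we see that $d$ is the same in all charts, and that $c_d=\lambda^dc_d'$. If $d$ were equal to 1, then $H_2$ would vanish in every chart, contradicting $\alpha>0$. So $d\ge2$.

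The smooth frames $e:=u_q(z,p(z))^{-1}\nu$ of $N^*$ satisfy $e=\lambda e'$. The dual frames therefore define a holomorphic structure $\mathcal L$ on $N\cong L_1$. The local sections $c_d\otimes e^{-d}$ glue to the required section $\Theta$.
\end{proof}

\section{Almost Kähler structures inducing the opposite orientation}

We can now prove our main result.

\begin{thm}\label{main}
Let $(M,g,J)$ be a compact connected Kähler surface. Then every almost Kähler structure $I$ on $(M,g)$ is parallel. If $I$ and $J$ induce opposite orientations, then $(M,g,J)$ is locally a product of two Riemann surfaces.
\end{thm}
\begin{proof}
By Proposition \ref{positive}, we may assume that we are in the setting of \S\ref{inv}. By Lemma \ref{first} and symmetry, it suffices to show that $\alpha=0$. Indeed, $S$ is then parallel, and the last assertion follows from the local de Rham theorem.

Assume that $\alpha>0$. Let $\mathcal L$, $d$ and $\Theta$ be given by Theorem \ref{poly}, and put $\ell:=L_1\cdot\omega_2=\mathcal L\cdot\omega_2$.

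{\em Step 1: $\ell\ge0$.} We apply Lemma \ref{stokes}(i) along $\F_1$. The restriction of $\Theta$ to $L_1$ is a section of $L_1^*\otimes\mathcal L^d$ which is holomorphic on the leaves of $\F_1$. If it is not identically zero, we get $(d-1)\ell\ge0$, hence $\ell\ge0$.

Otherwise $L_1=\ker\Theta$ on the dense open set where $\Theta\neq0$, so $b\equiv0$ by Lemma \ref{first}. In this case $\Theta$ is a section of $(\T^{1,0}M/L_1)^*\otimes\mathcal L^d$. Since $L_2\cdot\omega_2=-\beta=0$, we get $d\,\ell\ge0$.

{\em Step 2: $\beta=0$.} By \eqref{deg}, $K\cdot\omega_2=\beta-\ell\le\beta$. If $\beta>0$, then Theorem \ref{poly}(i), with the indices exchanged, gives $K\cdot\omega_2\ge3\beta$, a contradiction.

{\em Step 3: $\F_1$ is a fibration.} By Step 2, $\F_1$ is a regular holomorphic foliation. Its normal bundle $Q:=\T^{1,0}M/L_1$ satisfies $Q^2=0$ by Bott's vanishing theorem, and $Q\cdot\omega_2=0$ by \eqref{deg}. By the Hodge index theorem, $c_1(Q)=-t[\omega_2]$ for some $t\in\R$. Theorem \ref{poly}(i) reads
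$$3\alpha\le K\cdot\omega_1=\alpha+t\,\omega_1\cdot\omega_2,$$
so $t>0$. Consequently $c_2(M)=L_1\cdot Q=-t\ell\le0$.

By the Enriques--Kodaira classification \cite[Ch.~VI]{bhpv}, a compact Kähler surface with $c_2\le0$ is either birationally ruled over a curve of positive genus, or minimal of Kodaira dimension 0 or 1 with $c_2=0$. Kodaira dimension 0 is excluded since $K\cdot\omega_1>0$. There is thus a holomorphic map $\pi:M\to\Sigma$ onto a curve, with connected fibres, whose general fibre $G$ is rational or elliptic.

If $G$ were not a leaf of $\F_1$, we would have $G\cdot\omega_2>0$, and the map $\T^{1,0}G\to Q|_G$ would be non-zero. This would give
$$0\le\deg\T^{1,0}G\le Q\cdot G=-t\,\omega_2\cdot G<0.$$
So $G$ is a leaf, and $G\cdot\omega_2=0$. Every irreducible component of every fibre then has zero intersection with $\omega_2$, and is a leaf. Leaves are smooth and pairwise disjoint, so every fibre is a multiple of a smooth irreducible curve. Moreover, $[G]$ is a positive multiple of $[\omega_2]$ by the Hodge index theorem.

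{\em Step 4: conclusion.} If $G$ is rational, then $M$ is a $\C\mathrm P^1$-bundle over $\Sigma$. Thus $[\omega_1],[\omega_2]$ form a basis of $H^2(M,\R)$, and the signature vanishes. Hence
$$0=c_1^2-2c_2=L_1^2+Q^2=L_1^2=\frac{2(L_1\cdot\omega_1)(L_1\cdot\omega_2)}{\omega_1\cdot\omega_2}=-\frac{2\alpha\ell}{\omega_1\cdot\omega_2}.$$
But $\ell\neq0$ since $L_1\cdot G=2$. This contradicts $\alpha>0$.

If $G$ is elliptic, let $n_iG_i$ be the multiple fibres. The differential of $\pi$ vanishes exactly along the $G_i$, to order $n_i-1$, so
$$Q^*\cong\pi^*K_\Sigma\otimes\mathcal O\Big(\sum_i(n_i-1)G_i\Big).$$
Kodaira's canonical bundle formula \cite[\S V.12]{bhpv} states that $K$ is the tensor product of the right-hand side with the pull-back of a line bundle of degree $\chi(\mathcal O_M)=c_2/12=0$ on $\Sigma$. Since $K=L_1^*\otimes Q^*$, the real Chern class of $L_1$ vanishes. By \eqref{deg}, this again contradicts $\alpha>0$.
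\end{proof}

\begin{cor}\label{harm}
On a compact Kähler surface, every real harmonic $(1,1)$-form of constant length is parallel.
\end{cor}
\begin{proof}
Such a form is the sum of a constant multiple of $\omega$ and of an anti-self-dual harmonic form, which then has constant length. The latter is a constant multiple of the fundamental form of an almost Kähler structure, unless it vanishes.
\end{proof}

Applied to the Ricci form, this shows in passing that the exceptional alternative in \cite[Theorem 2]{adm} does not occur. We now turn to geometric formality.

\begin{cor}\label{formal}
A Kähler metric on a compact connected complex surface $M$ is geometrically formal if and only if all its harmonic forms are parallel. In this case, either $M$ is $\C\mathrm P^2$ or a fake projective plane, or the metric is locally a product of two Riemann surfaces.
\end{cor}
\begin{proof}
If all harmonic forms are parallel, so are their products, and the metric is formal. Conversely, assume that it is formal. For each real harmonic form $\psi$, the form $\psi\wedge*\psi$ is harmonic, so $\psi$ has constant length. By Proposition \ref{positive} and Corollary \ref{harm}, all harmonic 2-forms are parallel.

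Let $\sigma\ne0$ be a holomorphic 1-form. Then $i\sigma\wedge\bar\sigma$ is harmonic, hence parallel. So $\sigma$ is a holomorphic section of constant length of a parallel line subbundle of $\Omega^1_M$, and is itself parallel. This settles degree 1, and degree 3 follows by Hodge duality.

If $b^->0$, a non-zero parallel anti-self-dual form gives a local product decomposition. Assume that $b^-=0$. Then $b_1=0$, because $i\sigma\wedge\bar\sigma$ has non-zero anti-self-dual part for every holomorphic 1-form $\sigma\neq0$. Moreover $h^{2,0}=0$. Otherwise $K$ would be trivial, and $M$ would be a torus or a K3 surface, both of which have $b^->0$. Hence $M$ has the Betti numbers of $\C\mathrm P^2$.
\end{proof}

Every Kähler metric on $\C\mathrm P^2$ or on a fake projective plane is formal, since its harmonic forms are spanned by $1$, $\omega$ and $\omega^2$.

We end with a classical example, which shows that both the compactness and the dimension matter in Theorem \ref{main}.

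\begin{example}\label{kuga}
On the product of the upper half-plane with $\C^k$, with coordinates $(\zeta,w)$, let $\omega_2$ be the hyperbolic area form of the first factor, and let
$$\omega_1:=i\p\bar\p\phi,\qquad\text{where }\ \phi:=\frac{|\Im w|^2}{\Im\zeta}.$$
Then $\omega_1+\omega_2$ is a Kähler form, and $\omega_1-\omega_2$ is the fundamental form of a compatible almost Kähler structure. This structure is not parallel, because the kernel of $\omega_1$, spanned by $\p_\zeta+\sum_j\frac{\Im w_j}{\Im\zeta}\p_{w_j}$, is not holomorphic. Both forms are invariant under a transitive action of $\mathrm{SL}_2(\R)\ltimes\R^{2k}$.

For $k=1$ this is the complete homogeneous Kähler surface with Ricci eigenvalues $(-1,0)$, up to scale, mentioned in \cite{adm}. It satisfies $\phi_\zeta=-\frac i2\phi_w^2$, so the curves $C_x$ are parabolas. For $k=2$ the group has torsion-free cocompact lattices, coming from indefinite quaternion division algebras over $\mathbb Q$. The quotients are Kuga's families of abelian surfaces over Shimura curves. They are compact Kähler threefolds carrying a non-parallel almost Kähler structure.
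\end{example}

\begin{thebibliography}{99}

\bibitem{ad} V. Apostolov, T. Drăghici, {\em The curvature and the integrability of almost-Kähler manifolds: a survey}, arXiv:math/0302152.

\bibitem{adm} V. Apostolov, T. Drăghici, A. Moroianu, {\em A splitting theorem for Kähler manifolds whose Ricci tensors have constant eigenvalues}, Internat. J. Math. {\bf 12} (2001), 769--789.

\bibitem{bhpv} W. Barth, K. Hulek, C. Peters, A. Van de Ven, {\em Compact complex surfaces}, 2nd ed., Springer, 2004.

\bibitem{bb} E. Bedford, D. Burns, {\em Holomorphic mapping of annuli in $\C^n$ and the associated extremal function}, Ann. Scuola Norm. Sup. Pisa {\bf 6} (1979), 381--414.

\bibitem{bm} F. Bogomolov, M. McQuillan, {\em Rational curves on foliated varieties}, in: Foliation theory in algebraic geometry, Springer, 2016.

\bibitem{bo} J.-B. Bost, {\em Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IHÉS {\bf 93} (2001), 161--221.

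\bibitem{cp} F. Campana, M. Păun, {\em Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IHÉS {\bf 129} (2019), 1--49.

\bibitem{de} J.-P. Demailly, {\em Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. {\bf 1} (1992), 361--409.

\bibitem{dp} A. Derdzinski, J. H. Park, {\em Almost-product Kähler surfaces}, arXiv:2608.17710.

\bibitem{dsn} A. J. di Scala, P.-A. Nagy, {\em On the uniqueness of almost-Kähler structures}, C. R. Math. Acad. Sci. Paris {\bf 348} (2010), 423--425.

\bibitem{do} S. K. Donaldson, {\em Holomorphic discs and the complex Monge--Ampère equation}, J. Symplectic Geom. {\bf 1} (2002), 171--196.

\bibitem{ga} L. Garnett, {\em Foliations, the ergodic theorem and Brownian motion}, J. Funct. Anal. {\bf 51} (1983), 285--311.

\bibitem{go} S. I. Goldberg, {\em Integrability of almost Kaehler manifolds}, Proc. Amer. Math. Soc. {\bf 21} (1969), 96--100.

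\bibitem{gr} P. Griffiths, {\em Periods of integrals on algebraic manifolds, III}, Publ. Math. IHÉS {\bf 38} (1970), 125--180.

\bibitem{kp} M. Kalka, G. Patrizio, {\em Locally Monge--Ampère foliations}, arXiv:1311.1226.

\bibitem{kot} D. Kotschick, {\em On products of harmonic forms}, Duke Math. J. {\bf 107} (2001), 521--531.

\bibitem{my} F. Maitani, H. Yamaguchi, {\em Variation of Bergman metrics on Riemann surfaces}, Math. Ann. {\bf 330} (2004), 477--489.

\bibitem{mp} A. Moroianu, M. Pilca, {\em Conformal product structures on compact Kähler manifolds}, arXiv:2405.08430.

\bibitem{na} P.-A. Nagy, {\em On length and product of harmonic forms in Kähler geometry}, Math. Z. {\bf 254} (2006), 199--218.

\bibitem{sek} K. Sekigawa, {\em On some compact Einstein almost Kähler manifolds}, J. Math. Soc. Japan {\bf 39} (1987), 677--684.

\bibitem{sem} S. Semmes, {\em Complex Monge--Ampère and symplectic manifolds}, Amer. J. Math. {\bf 114} (1992), 495--550.

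\bibitem{sf} T. Sferruzza, {\em Geometrically formal Hermitian metrics on compact complex surfaces}, arXiv:2611.19531.

\bibitem{siu} Y.-T. Siu, {\em Analyticity of sets associated to Lelong numbers and the extension of closed positive currents}, Invent. Math. {\bf 27} (1974), 53--156.

\bibitem{th} O. Thom, {\em About $\mathcal C^\infty$ foliations by holomorphic curves on complex surfaces}, arXiv:2105.05136.

\end{thebibliography}

\end{document}
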